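\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\fg}{\mathfrak g}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Frob}{Frob}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{pr}[subsubsection]{Proposition}
\newtheorem{lm}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{df}[subsubsection]{Definition}
\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{section}

\begin{document}

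\title{Gaussian values of automorphic forms over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the random wave conjecture for newforms of squarefree level on $\PGL_2$ over a global function field, in the limit of a large constant field: their values have Gaussian moments, and distinct forms are independent. The argument computes the monodromy group of a Hecke eigensheaf from the microlocal interpretation of its Whittaker coefficients.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

\subsubsection{} A Hecke--Maass cusp form of large eigenvalue or large level is expected to behave like a random wave. Once it is normalized in $L^2$, its values should follow the standard Gaussian law (\cite{Be}, \cite{HR}), and distinct forms should be independent (\cite{HHL}). The results known to us concern moments of order at most four. The second moment is governed by quantum unique ergodicity (\cite{Li}, \cite{So}), and the third by the triple product formula (\cite{Wa}). The fourth is known for dihedral forms (\cite{HK}), and in general under the Lindel\"of hypothesis (\cite{BK}).

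\subsubsection{} The conjecture also makes sense over the function field of a curve over $\Fq$. There Sawin (\cite{Saw}) used Hecke eigensheaves to bound the largest value of a newform. To our knowledge the distribution of the values has not been determined. In this paper we determine it in the limit of large $q$, for $\PGL_2$, any curve and any squarefree level.

\subsection{Automorphic forms and local systems.}

\subsubsection{} Let $q$ be odd. Let $X$ be a smooth projective geometrically connected curve of genus $g$ over $\Fq$, with function field $F$. Let $S\subset X$ be a reduced divisor of degree $n\geq 0$. Put
$$\cB=\PGL_2(F)\backslash\PGL_2(\mathbb A_F)/K_0(S),$$
and let $\mu$ be the probability measure on $\cB$ induced by Haar measure. A point of $\cB$ is a rank two bundle $E$ with a line in each fiber over $S$, up to tensoring by a line bundle.

A cuspidal newform $f$ of level $S$ is a function on $\cB$. We call it \emph{normalized} if it is real and $\int f^2\,d\mu=1$. This determines it up to sign.

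\subsubsection{} The Langlands correspondence (Drinfeld; see \cite{Laf}) attaches to $f$ a rank two local system $\sigma$ on $X\setminus S$. It is pure of weight zero, has trivial determinant, and has non-trivial unipotent local monodromy at each point of $S$. Its geometric monodromy group is either finite or $\SL_2$, because the identity component is semisimple (\cite{De}).

\begin{df}
We call $f$ and $\sigma$ \emph{non-exceptional} if the geometric monodromy group of $\sigma$ is $\SL_2$.
\end{df}

If $S\neq\emptyset$, every newform is non-exceptional. For $S=\emptyset$ some condition is needed, since a dihedral form vanishes on half of $\cB$.

\subsection{Main result.}

\subsubsection{} Throughout we assume $3g+n\geq 7$, and we put
$$N=2^{3g-3+n}\geq 16.$$
Let $\gamma_k$ be the $k$-th moment of the standard Gaussian: it is $(k-1)!!$ for even $k$, and $0$ for odd $k$.

\begin{thm}\label{main}
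There is a subset $\Omega\subset\cB$ with $\mu(\Omega)=1-O(q^{-1})$ and the following property. Let $f_1,\dots,f_r$ be normalized non-exceptional newforms of level $S$, none of which is a twist of another by a character. Then for $0\leq k_i<N$,
$$\int_\Omega f_1^{k_1}\cdots f_r^{k_r}\,d\mu=\gamma_{k_1}\cdots\gamma_{k_r}+O(q^{-1/2}).$$
The implied constants depend only on $g$, $n$ and $r$.
\end{thm}

\begin{cor}\label{law}
\begin{enumerate}
\item There is a function $q_0(g,n)$ with the following property. Fix $r$, and take any sequence of data $(X,S,f_1,\dots,f_r)$ as above with $g+n\to\infty$ and $q\geq q_0(g,n)$. Then the law of $(f_1,\dots,f_r)$ on $(\cB,\mu)$ converges to that of $r$ independent standard Gaussians.
\item Fix $g$ and $n\geq 1$. As $q\to\infty$, the law of any normalized newform converges to that of the trace of a Haar random matrix in $\mathrm{USp}(N)$ if $g$ is even, and in $\mathrm O(N)$ if $g$ is odd.
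\end{enumerate}
\end{cor}

\begin{rem}
These statements hold for every individual form, with no averaging over forms or curves. The set $\Omega$ plays the role of the compact set in the classical conjecture. We do not prove the conjecture for fixed $q$.
\end{rem}

\subsubsection{} On $\Omega$ the values of $f$ are traces of Frobenius on a local system $L$. It is the Hecke eigensheaf of $\sigma$, pulled back to an open subset $U$ of a projective space of extensions (Section \ref{cone}). Theorem \ref{main} comes from the following geometric statement.

\begin{thm}\label{mono}
Let $\sigma_1,\dots,\sigma_r$ be non-exceptional, none a twist of another. Then each $L_i$ has rank $N$. Its geometric monodromy group $G_i$ is $\Sp_N$ if $g$ is even. If $g$ is odd, then $\SO_N\subset G_i\subset \mathrm O_N$, and $G_i=\mathrm O_N$ when $S\neq\emptyset$. The geometric monodromy group of $\bigoplus L_i$ contains $\prod G_i^0$.
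\end{thm}

\subsection{Outline of the argument.}

\subsubsection{} The guiding idea comes from Bogdanova's paper \cite{Bo}. The generically regular components of the global nilpotent cone are indexed by degrees of divisors. She shows that the Whittaker coefficient at a divisor is the microstalk along the corresponding component, provided that component is extremal in the singular support. For the zero divisor this goes back to \cite{FR} and \cite{NT}. In \cite{Bo} the identity turns a non-zero microstalk into a non-zero coefficient.

We use it in the opposite direction. The Whittaker coefficients of an eigensheaf are known, so they tell us its microstalks. When a component is the conormal variety of a hypersurface, its microstalk describes the local monodromy around that hypersurface.

\subsubsection{} In rank two the hypersurfaces correspond to degrees $e\leq g$. We prove (Theorem \ref{vanishing}) that the vanishing cycles in degree $e$ form the Whittaker coefficient
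$$\sigma_{y_1}\otimes\cdots\otimes\sigma_{y_e},$$
on which inertia acts by the sign $(-1)^{g-e}$.

The two extremal degrees then do the work. The smallest gives an element of the monodromy group that fixes a subspace of codimension one or two. The largest gives a subquotient on which the identity component acts irreducibly, and which is too big for the other inertia elements to move. Together they force a classical group (Section \ref{big}). Deligne's equidistribution theorem finishes the proof (Section \ref{values}).

\subsubsection{} The proof in \cite{Bo} is complex analytic, so we cannot quote it in characteristic $p$. We use instead Drinfeld's description of the eigensheaf as a Radon transform (\cite{Dr}). The components and their multiplicities were found in this way by Laumon (\cite{La1}) for $S=\emptyset$, and by Sawin (\cite{Saw}) for $X=\mathbb P^1$. In genus two over $\mathbb C$, the local monodromy is studied in \cite{DPS}. Passing from local monodromy to a classical group is the method of Katz (\cite{Ka}).

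\subsection{Notations and conventions.}

\subsubsection{Sheaves.} We use $\Ql$-sheaves, and fix an isomorphism $\Ql\cong\mathbb C$ and a non-trivial additive character $\psi$ of $\Fq$. Geometric statements are made over $\overline{\mathbb F}_q$. A \emph{monodromy group} is the Zariski closure of the image of the geometric fundamental group.

\subsubsection{The curve.} We write $\omega$ for the canonical bundle, $X^{(a)}$ for symmetric powers, and $j:X\setminus S\to X$ for the inclusion. The letter $B$ denotes a subset of the geometric points of $S$, viewed as a divisor.

The integer $d$ is always sufficiently large in terms of $g$ and $n$, and $m=d-g$. We fix a line bundle $M$ of degree $d$, and put $P=|M|\cong\mathbb P^m$. The dual projective space is $P^\vee$, and $H_\xi\subset P$ is the hyperplane of $\xi\in P^\vee$. The local system $\sigma$ is always non-exceptional.

\section{Generalities.}

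\subsection{Symmetric powers.}

Let $\sigma^{(d)}$ be the $d$-th symmetric power of $j_*\sigma$. It is a sheaf on $X^{(d)}$, with stalk $\bigotimes_i\operatorname{Sym}^{m_i}(j_*\sigma)_{x_i}$ at $\sum m_ix_i$. The complex $\sigma^{(d)}[d]$ is perverse, pure and self-dual. For $a+b+|B|=d$ consider the finite map
$$\varphi_{a,b,B}:X^{(a)}\times X^{(b)}\to X^{(d)},\qquad (A_1,A_2)\mapsto A_1+A_2+B.$$

\begin{lm}\label{local}
On every strict henselization of $X^{(d)}$, the sheaf $\sigma^{(d)}$ is an iterated extension of the complexes $(\varphi_{a,b,B})_*\Ql[-|B|]$, each occurring once.
\end{lm}

\begin{proof}
Both sides factor over the points of a divisor, so we may work near one point $x\in X$. There $j_*\sigma$ is an extension of $j_!\Ql$ by $\Ql$. Hence its symmetric power is filtered by the direct images, under addition of divisors, of $\Ql\boxtimes(j_!\Ql)^{(b)}$. If $x\notin S$, the last factor is constant. If $x\in S$, it is the kernel of the surjection from the constant sheaf on $X^{(b)}$ to the constant sheaf on $x+X^{(b-1)}$.
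\end{proof}

Put $K=\sigma^{(d)}|_P$.

\begin{pr}\label{K}
\begin{enumerate}
\item $K[m]$ is a simple self-dual perverse sheaf.
\item If $\sigma'$ is not a twist of $\sigma$, then $K'\not\cong K$.
\item $R\Gamma(P,K)=0$.
\end{enumerate}
\end{pr}

\begin{proof}
One of $a,b$ is at least $2g-1$, so the composite of $\varphi_{a,b,B}$ with the Abel--Jacobi map is smooth. By Lemma \ref{local}, $\sigma^{(d)}$ is locally acyclic over $\Pic^d$. Therefore $K[m]$ is self-dual. As it is a sheaf placed in degree $-m$, it is the intermediate extension of its generic local system.

Let $P'$ be a component of the cover of $P$ that orders the points $x_1,\dots,x_d$ of a general divisor. For $s\neq t$, the variety $P'$ dominates $\{(x,y,D):x+y\leq D\}$, which is a projective bundle over $X^2$. So $(x_s,x_t):P'\to X^2$ is dominant. A subalgebra of a product of simple Lie algebras that surjects onto each pair of factors is the whole product (\cite{Ri}). Hence the monodromy of $\bigoplus_s x_s^*\sigma$ has Lie algebra $\mathfrak{sl}_2^d$. So $K=\bigotimes_s x_s^*\sigma$ is irreducible on $P'$, which proves (1).

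In (2), the monodromy of $\sigma\oplus\sigma'$ has Lie algebra $\mathfrak{sl}_2^2$. Otherwise this Lie algebra is conjugate to the diagonal, whose normalizer in $\SL_2^2$ is $\{(x,\pm x)\}$, and $\sigma'$ is a twist of $\sigma$. The previous argument now gives $\mathfrak{sl}_2^{2d}$ on $P'$, and (2) follows.

Part (3) is Deligne's vanishing theorem. The direct image of $\sigma^{(d)}$ on $\Pic^d$ is pure. Over any finite extension of $\Fq$, the Fourier coefficients of its trace function are the coefficients of $T^d$ in $L(\sigma\otimes\chi,T)$, for characters $\chi$ of the Picard group. These $L$-functions are polynomials of degree $4g-4+n<d$. A pure complex with vanishing trace functions is zero.
\end{proof}

\subsection{The Whittaker expansion.}

Suppose that $M$ is defined over $\Fq$. By Serre duality, $\xi\in H^0(M)^*$ defines an extension
$$0\to\omega\to E_\xi\to M\to 0.$$
We give $E_\xi$ the lines $\omega_x$ for $x\in S$. Let $\lambda$ be the trace function of $\sigma^{(d)}$; it is real. The Whittaker expansion of the newform (\cite{Dr}, \cite{Saw}) reads
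\begin{equation}\label{whit}
f(E_\xi)=c_f\,q^{-d/2}\sum_{0\neq s\in H^0(M)}\psi(\xi(s))\,\lambda(\operatorname{div}s),
\end{equation}
where $c_f$ does not depend on $d$, $M$ or $\xi$. Summing over the multiples of each $s$ and using Proposition \ref{K}(3), we get for $\xi\neq0$
\begin{equation}\label{hyper}
f(E_\xi)=c_f\,q^{1-d/2}\sum_{D\in H_\xi(\Fq)}\lambda(D).
\end{equation}

\subsection{The Radon transform.}

Let $R$ be the complex on $P^\vee$ obtained by pulling $K$ back to the universal hyperplane and pushing forward. Its stalk at $\xi$ is $R\Gamma(H_\xi,K)$.

\begin{pr}\label{radon}
If $R\neq 0$, then $R[2m-1]$ is a simple perverse sheaf, and it determines $K$.
\end{pr}

\begin{proof}
Let $\pi:H^0(M)\setminus 0\to P$ be the projection. Since $R\Gamma(P,K)=0$, the $!$- and $*$-extensions of $\pi^*K[m+1]$ across the origin agree. So this extension is a simple perverse sheaf, and so is its Fourier transform (\cite{La2}). There is a triangle
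\begin{equation}\label{triangle}
R\Gamma(P,K)[-1]\to R\Gamma_c\bigl(H^0(M)\setminus0,\ \pi^*K\otimes\xi^*\mathcal L_\psi\bigr)\to R\Gamma(H_\xi,K)(-1)[-2],
\end{equation}
in families over $\xi\neq0$. Thus, away from the origin, the Fourier transform is the pullback of $R$ up to shift and twist. The last claim is Fourier inversion.
\end{proof}

\section{The nilpotent cone.}\label{cone}

\subsection{Tangent hyperplanes.}

Let $Y_{a,b,B}=\varphi_{a,b,B}^{-1}(P)$. It is smooth of dimension $m-|B|$, and finite over $P$. For an effective divisor $A$, let $\langle A\rangle\subset P^\vee$ consist of the $\xi$ that vanish on $H^0(M(-A))$.

\begin{lm}\label{tangent}
Let $y=(A_1,A_2)\in Y_{a,b,B}$ and $A=\gcd(A_1,A_2)$. The preimage of $H_\xi$ in $Y_{a,b,B}$ is singular at $y$ if and only if $\xi\in\langle A+B\rangle$.
\end{lm}

\begin{proof}
Put $D=A_1+A_2+B$. The tangent space of $X^{(d)}$ at $D$ consists of principal parts with poles bounded by $D$. The image of $d\varphi_{a,b,B}$ consists of those with poles bounded by $\operatorname{lcm}(A_1,A_2)=D-A-B$. The tangent space of $P$ consists of the principal parts of global functions. So the image of the tangent space of $Y_{a,b,B}$ is $H^0(M(-A-B))$, modulo the section defining $D$.
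\end{proof}

\begin{df}
For $d=2\alpha+e+|B|$ with $\alpha,e\geq0$, put
$$C_{e,B}=\{(A,D',\xi)\in X^{(\alpha)}\times X^{(e)}\times P^\vee:\ 2A+D'+B\in|M|,\ \ \xi\in\langle A+B\rangle\}.$$
Let $W_{e,B}\subset P^\vee$ be its image, and let $U$ be the complement of all the $W_{e,B}$.
\end{df}

\begin{rem}
The condition $\xi\in\langle A+B\rangle$ says that $M(-A-B)\to M$ lifts to $E_\xi$. The divisor $D'$ then gives a nilpotent Higgs field on $E_\xi$. It kills this line subsheaf, has poles at $B$, and vanishes at $D'$. So the $C_{e,B}$ represent the components of the global nilpotent cone, and $e$ is the degree that indexes them in \cite{Bo}. We do not use this remark in the proofs.
\end{rem}

The map $(A,D')\mapsto 2A+D'$ to the Picard variety is smooth, because $q$ is odd and one of $\alpha,e$ is large. So $C_{e,B}$ is smooth of dimension
$$(\alpha+e-g)+(\alpha+|B|-1)=m-1.$$
If $e>g$, then $D'$ moves in its linear system while $A$ and $\xi$ stay fixed. Hence $W_{e,B}$ has codimension at least two.

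The set $U$ is open, dense and independent of $\sigma$. By Lemmas \ref{local} and \ref{tangent}, the universal hyperplane over $U$ is locally acyclic relative to $K$. So $R|_U$ is lisse. By Proposition \ref{radon} it is concentrated in degree $m-1$.

\begin{df}
Put $L=\mathcal H^{m-1}(R)|_U\bigl(\tfrac{m-1}{2}\bigr)$. Let $V$ be its geometric generic fiber, and $G\subset\GL(V)$ its monodromy group.
\end{df}

The local system $L$ is pure of weight zero. Cup product gives it a non-degenerate bilinear form, which is defined over $\Fq$ when $M$ is. The form on $K$ has sign $(-1)^d$, so the form on $L$ has sign $(-1)^{d+m-1}=(-1)^{g-1}$. It is alternating for even $g$ and symmetric for odd $g$.

\subsection{The rank.}

\begin{pr}\label{rank}
The rank of $L$ is $N$. In particular, $R[2m-1]$ is the intermediate extension of an irreducible local system on $U$.
\end{pr}

\begin{proof}
On a projective variety, the Euler characteristic of a complex depends only on its local classes in the Grothendieck group (Deligne, see \cite{Il}). So for $\xi\in U$, Lemma \ref{local} gives
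$$\chi(H_\xi,K)=\sum_{a,b,B}(-1)^{|B|}\chi_{a,b},$$
where $\chi_{a,b}$ is the Euler characteristic of the smooth hyperplane section of $Y_{a,b,B}$.

On $X^{(a)}$, let $x$ be the class of the divisors through a given point, and let $\theta$ be the theta class. The total Chern class of $X^{(a)}$ is $(1+x)^{a-g+1}e^{-\theta/(1+x)}$. The direct image of $x^i$ on $\Pic^a$ is $\operatorname{Res}_{x=0}x^{i-a+g-1}e^{\theta/x}\,dx$ (\cite[Chapters VII, VIII]{ACGH}).

The variety $Y_{a,b,B}$ is a fiber product of $X^{(a)}$ and $X^{(b)}$ over the Jacobian, and it has trivial normal bundle in their product. Its hyperplane class is $h=x_1+x_2$. Since $\int e^{w\theta}=w^g$, we obtain
$$\chi_{a,b}=\operatorname{Res}\ \frac h{1+h}\Bigl(\frac{1+x_1}{x_1}\Bigr)^{a-g+1}\Bigl(\frac{1+x_2}{x_2}\Bigr)^{b-g+1}\Bigl(\sum_{i=1}^2\frac1{x_i(1+x_i)}\Bigr)^g dx_1dx_2.$$
Substitute $z_i=x_i/(1+x_i)$. Then $\chi_{a,b}$ is the coefficient of $z_1^az_2^b$ in
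$$\frac h{1+h}\cdot\frac{\bigl(z_2(1-z_1)^2+z_1(1-z_2)^2\bigr)^g}{(1-z_1)^2(1-z_2)^2}.$$
Summing over $a$ and $b$ amounts to setting $z_1=z_2=z$. Summing over $B$ multiplies by $(1-z)^n$. So $\chi(H_\xi,K)$ is the coefficient of $z^d$ in
$$\frac{(2z)^{g+1}(1-z)^{2g-4+n}}{1+z}.$$
The numerator is a polynomial, so for large $d$ this coefficient is
$$(-1)^d(-2)^{g+1}2^{2g-4+n}=(-1)^{m-1}N.$$
The second assertion follows from Proposition \ref{radon}.
\end{proof}

\subsection{General points of the hypersurfaces.}

Let $e\leq g$, so that $\alpha$ is large. The fibers of $(A,D')\mapsto D'$ are unions of very ample complete linear systems. So at a general point of any component of $C_{e,B}$:
\begin{itemize}
\item $D'=y_1+\dots+y_e$ is a general divisor of degree $e$;
\item $A=a_1+\dots+a_\alpha$ is reduced and disjoint from $D'$ and $S$;
\item $\xi(s)=\sum_ic_i\,s(a_i)+\sum_{x\in B}c_x\,s(x)$, with general coefficients.
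\end{itemize}

\begin{lm}\label{node}
At such a point, write $D'=D_1+D_2$ in any way, and put $y=(A+D_1,A+D_2)\in Y_{a,b,B}$. Then the preimage of $H_\xi$ has an ordinary double point at $y$.
\end{lm}

\begin{proof}
Choose local parameters $t_i$ at $a_i$. On $X^{(a)}\times X^{(b)}$ we use as coordinates the positions $u_i,v_i$ of the two points near $a_i$, and the positions $z_j$ of the points near $y_j$.

Along $Y_{a,b,B}$ the section $s$ vanishes on $B$. Near $a_i$ it is a unit times $(t_i-u_i)(t_i-v_i)$. So the quadratic part of $\xi(s)$ is
$$Q=\sum_ic_i'\,u_iv_i,$$
where the $c'_i$ are general. The tangent space of $Y_{a,b,B}$ is defined by
$$\sum_i(u_i+v_i)\eta(a_i)+\sum_jz_j\eta(y_j)=0\qquad\text{for all }\eta\in H^0(\omega).$$
As $D'$ is general of degree at most $g$, it imposes independent conditions on $H^0(\omega)$. So these equations determine the $z_j$. They cut out the subspace of the $(u,v)$ on which $\sum_i(u_i+v_i)\eta(a_i)=0$ for all $\eta\in H^0(\omega(-D'))$.

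The form $Q$ is non-degenerate on this subspace if and only if the dual form is non-degenerate on its annihilator. Up to a constant, the latter is the form
$$\eta\mapsto\sum_i\eta(a_i)^2/c'_i\qquad\text{on }H^0(\omega(-D')).$$
Since $\alpha>2g-2$, the map $\eta\mapsto(\eta(a_i))_i$ is injective. By the Cauchy--Binet formula, the discriminant is a non-zero polynomial in the $1/c_i'$.
\end{proof}

\begin{pr}\label{reflexive}
For $e\leq g$, each component of $C_{e,B}$ maps birationally onto a hypersurface $W\subset P^\vee$. A general point of $W$ has exactly one preimage in the disjoint union of all the $C_{e',B'}$.
\end{pr}

\begin{proof}
Consider the scheme of pairs $(y,\xi)$ such that the preimage of $H_\xi$ is singular at $y$. By Lemma \ref{node}, it is unramified over $P^\vee$ at the points considered there. \'Etale locally, $C_{e,B}$ has an unramified map to this scheme. So $C_{e,B}\to P^\vee$ is generically unramified, and the image $W$ of a component is a hypersurface.

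Let $s$ define $D=2A+D'+B$. Along $C_{e,B}$ we have $\xi(s)=0$, and the derivative $\dot s$ lies in $H^0(M(-A-B))$. Therefore $\dot\xi(s)=-\xi(\dot s)=0$. So $D$ is the tangent hyperplane of $W$ at a general point $\xi$, and it is determined by $\xi$.

Any component of a $C_{e',B'}$ that dominates $W$ has $e'\leq g$, so it gives the same $D$. Finally, $D$ determines $A$, $D'$ and $B$. Thus the map is generically injective, and hence birational.
\end{proof}

\section{Whittaker coefficients as vanishing cycles.}

Fix $e\leq g$ and a component $W$ of $W_{e,B}$. Let $I\subset\Gamma$ be the inertia and decomposition groups at its generic point. By Proposition \ref{reflexive}, $\Gamma/I$ is the Galois group of the function field of a component of $C_{e,B}$. So an open subgroup of $\Gamma$ acts on each stalk $\sigma_{y_j}$.

The next theorem is the analogue, in our setting, of the microstalk formula of \cite{Bo}.

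\begin{thm}\label{vanishing}
Put $\Phi=V/V^I$.
\begin{enumerate}
\item $\dim\Phi=2^e$. The group $I$ acts on $\Phi$ trivially if $e\equiv g\pmod 2$, and by the non-trivial quadratic character otherwise.
\item As a representation of an open subgroup of $\Gamma$, the space $\Phi$ is the twist of $\sigma_{y_1}\otimes\cdots\otimes\sigma_{y_e}$ by a character.
\end{enumerate}
\end{thm}

\begin{proof}
Let $T$ be the henselization of $P^\vee$ at the generic point $\xi$ of $W$. Consider the universal hyperplane over the trait $T$. By Proposition \ref{rank}, $R|_T$ has special stalk $V^I$, concentrated in degree $m-1$. By proper base change, $\Phi[1-m]$ is the cohomology of the vanishing cycles of $K$, up to a Tate twist.

We compute these using Lemma \ref{local}. Let $(A,D',\xi)$ be the unique preimage of $\xi$. By Lemma \ref{tangent} and Proposition \ref{reflexive}, the only singular points of the preimages of $H_\xi$ in all the $Y_{a,b,B'}$ are the $2^e$ points $(A+D_1,A+D_2)$, with $B'=B$. They all lie over $D=2A+D'+B$, and by Lemma \ref{node} they are ordinary double points.

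Each family of hyperplane sections has regular total space, since the universal one is a projective bundle over $Y_{a,b,B}$. Its fibers have dimension $\nu=m-|B|-1$. By \cite[Expos\'e XV]{SGA7}, each double point has vanishing cycles of rank one, in degree $\nu$. Inertia acts on them trivially if $\nu$ is odd, and by the non-trivial quadratic character if $\nu$ is even. After the shift by $|B|$ they lie in degree $m-1$. Moreover
$$\nu+1=d-g-|B|\equiv e-g\pmod 2.$$
So $\Phi$ has dimension $2^e$, and its composition factors are the characters stated in (1).

Now make a finite separable extension of the residue field, over which the points of $D$ are rational. On the henselization at $D$, the sheaf $\sigma^{(d)}$ is an external product over these points. The factors at $y_1,\dots,y_e$ are lisse. So near $D$ we have $K\cong\bigl(\bigotimes_jy_j^*\sigma\bigr)\otimes K^\flat$ for some $K^\flat$. Hence $\Phi$ is the tensor product of $\bigotimes_j\sigma_{y_j}$ with the vanishing cycles of $K^\flat$. The latter have rank one, by the dimension count. This proves (2), and shows that $I$ acts on $\Phi$ by scalars.
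\end{proof}

\begin{ntn*}
\end{ntn*}
Let $u$ be the dimension of an irreducible $G^0$-submodule of $V$. Since $G$ is irreducible, $u$ does not depend on the submodule, by Clifford's theorem.

\begin{cor}\label{lower}
If $e\leq g$ and $d-e-|B|$ is even for some $B$, then $u\geq 2^e$.
\end{cor}

\begin{proof}
Then $C_{e,B}$ is non-empty. At its generic points $(y_1,\dots,y_e)$ is the generic point of $X^e$. So every small open subgroup of $\Gamma$ has Zariski dense image in $\SL_2^e$, and acts irreducibly on $\Phi$. Some open subgroup of $\Gamma$ maps into $G^0$. Hence $V$ has a $G^0$-constituent of dimension at least $\dim\Phi$.
\end{proof}

\section{Big monodromy.}\label{big}

\subsection{A group-theoretic criterion.}

Statements of the following kind are well known; see \cite[Chapter 1]{Ka} and \cite{GS}. We prove the version that we need.

\begin{lm}\label{group}
Let $G\subset\GL(V)$ be a closed irreducible subgroup that preserves a non-degenerate symmetric or alternating form, and let $N=\dim V$. Suppose that a subset $\cT$ generates a Zariski dense subgroup of $G$. Define $u$ as above.
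\begin{enumerate}
\item If each $\tau\in\cT$ is unipotent or has $\rk(\tau-1)<u$, then $G^0$ is irreducible.
\item Suppose that $G^0$ is irreducible, and that $N\geq16\rho^2$ for an integer $\rho\geq1$. Suppose also that $\rk(\tau-1)<N/2\rho$ for all $\tau\in\cT$, and that $1\leq\rk(\tau_0-1)\leq\rho$ for some $\tau_0\in G$. Then $G^0$ is $\SO(V)$ or $\Sp(V)$.
\end{enumerate}
\end{lm}

\begin{proof}
(1) Let $V_0$ be an irreducible $G^0$-submodule. Unipotent elements lie in $G^0$, so they preserve $V_0$. If $\rk(\tau-1)<u$, then $\tau$ fixes a non-zero vector of $V_0$. So $\tau V_0\cap V_0\neq0$, and $\tau V_0=V_0$. Hence $V_0$ is stable under $G$.

(2) The Lie algebra $\fg$ of $G$ is semisimple. The element $\tau_0$ is not scalar, so $\tau_0Z\tau_0^{-1}-Z\neq0$ for some $Z\in\fg$. This difference has rank at most $2\rho$. The elements of rank at most $2\rho$ form a closed invariant cone in $\fg$. By the Borel fixed point theorem, this cone contains a long root vector of some simple ideal $\fg_1$.

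Write $V=V_1\otimes V'$, with $V_1$ an irreducible $\fg_1$-module. The rank of the root vector is a multiple of $\dim V'$. So $\dim V'\leq2\rho$ and $\dim V_1\geq N/2\rho>2\rho$. The other simple ideals act through $V'$, so $G$ normalizes $\fg_1$. Hence each $\tau\in G$ has the form $\tau_1\otimes\tau'$.

If $w\in V'$ is not an eigenvector of $\tau'$, then $\tau-1$ is injective on $V_1\otimes w$, and $\rk(\tau-1)\geq N/2\rho$. So $\tau'$ is scalar for all $\tau\in\cT$. As $G$ is irreducible, $\dim V'=1$ and $\fg$ is simple.

Let $l$ be the rank of $\fg$. By \cite{CSUW}, $\fg$ is generated by $t$ long root vectors, where $t\leq l+1$ in types $A,B,D$, $t=2l$ in type $C$, and $t\leq5$ in the exceptional types. The sum of their images is a non-zero submodule, so $N\leq2\rho t$. In particular $t\geq8\rho$, and $\fg$ is classical.

In types $A,B,D$ we get $l\geq8\rho-1$. A non-trivial irreducible representation other than the standard one and its dual has dimension at least $l(l+1)/2>2\rho(l+1)$. In type $C$ we get $l\geq4\rho$, and such a representation has dimension at least $2l^2-l-1>4\rho l$. So $V$ is standard or dual to standard. The invariant form then determines $G^0$.
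\end{proof}

\subsection{The unramified case.}

When $S=\emptyset$ and $d\not\equiv g\pmod 2$, the degree $e=g$ does not occur. We get a large subquotient from the degree $g+1$ instead.

\begin{lm}\label{unram}
If $S=\emptyset$ and $d\not\equiv g\pmod2$, then $u\geq2^{g+1}$.
\end{lm}

\begin{proof}
We use the Hecke eigensheaf $\Aut_\sigma$ on $\Bun_2$ (\cite{Dr}; \cite[Theorem 1.3 and Section 9]{FGV}). It is perverse and irreducible on each component. It is invariant under tensoring by line bundles, because $\det\sigma$ is trivial. Let $\cP_{d'}$ be the stack of extensions of a line bundle $M'$ of degree $d'$ by $\omega$, where $H^1(M')=0$. For every $d'$, the pullback of $\Aut_\sigma$ to $\cP_{d'}$, shifted by $\dim\cP_{d'}-\dim\Bun_2$, is the perverse sheaf obtained from $\sigma^{(d')}$ by fiberwise Fourier transform. Its stalks are the middle terms of \eqref{triangle}, up to shift and twist.

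Take first $d'=d$. The twists of the $E_\xi$ by line bundles of degree zero are dense in their component of $\Bun_2$. So $\Aut_\sigma$ has a generic local system with fiber $V$ there, and its monodromy group has identity component $G^0$.

Now take $d'=g+1$. After tensoring by a line bundle, $\cP_{g+1}$ maps to the same component. For general $M'$, the system $|M'|$ is a pencil. A general hyperplane in it is a general divisor $D$ of degree $g+1$. The stalk $\sigma^{(g+1)}_D=\bigotimes_{y\in D}\sigma_y$ is irreducible under every open subgroup of the Galois group of the generic point of $\cP_{g+1}$.

The boundary map of \eqref{triangle} goes from this stalk to $H^2(|M'|,\sigma^{(g+1)})$, so it is zero or injective. It is not injective, because $\sigma^{(g+1)}$ is not constant along the pencil: inertia at a branch point permutes the tensor factors non-trivially. So $\sigma^{(g+1)}_D$ is a quotient of the generic stalk of $\Aut_\sigma$ along $\cP_{g+1}$.

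By perversity on $\cP_{g+1}$, this stalk lies in degree $-\dim\Bun_2$. In that degree, the stalks of an intermediate extension are subspaces of the generic fiber $V$, stable under a decomposition group. We conclude as in Corollary \ref{lower}.
\end{proof}

\subsection{Proof of Theorem \ref{mono}.}

\subsubsection{One local system.} Let $\cT$ be the union of the images of all inertia groups along the hypersurfaces in $P^\vee\setminus U$. Projective space is simply connected, so by purity of the branch locus $\cT$ generates a dense subgroup of $G$.

By Theorem \ref{vanishing}, an element of $\cT$ coming from degree $e\leq g$ has $\rk(\tau-1)\leq2^e$. It is unipotent if $e\equiv g\pmod2$. So the non-unipotent elements have $\rk(\tau-1)\leq2^{g-1}$. There are three cases.
\begin{itemize}
\item If $S\neq\emptyset$, every $e\leq g$ occurs, with $|B|=0$ or $1$. Corollary \ref{lower} gives $u\geq2^g$.
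\item If $S=\emptyset$ and $d\equiv g$, all elements of $\cT$ are unipotent.
\item If $S=\emptyset$ and $d\not\equiv g$, Lemma \ref{unram} gives $u\geq2^{g+1}$.
\end{itemize}
In each case $G^0$ is irreducible, by Lemma \ref{group}(1).

Suppose that $S\neq\emptyset$ or that $d$ is even. Then $e=0$ occurs, so $G$ contains a pseudo-reflection. The assumption $3g+n\geq7$ gives $2g+n>4$, that is, $2^g<N/2$. So Lemma \ref{group}(2) applies with $\rho=1$. If $g$ is odd, the pseudo-reflection has determinant $-1$, so $G=\mathrm O_N$.

Suppose that $S=\emptyset$ and $d$ is odd. Then $e=1$ occurs. Here $g\geq3$, so $N\geq64$ and $2^g<N/4$. Lemma \ref{group}(2) applies with $\rho=2$.

\subsubsection{Several local systems.} We use the Goursat--Kolchin--Ribet criterion (\cite[Proposition 1.8.2]{Ka}), which applies to $\Sp_N$ and $\SO_N$ for $N\geq16$. Since the $L_i$ are self-dual, it suffices to exclude an isomorphism $L_i\cong L_{i'}\otimes\chi$, with $i\neq i'$ and $\chi$ of rank one.

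Suppose that one exists. Along any hypersurface, the inertia invariants of $L_i$ and of $L_{i'}$ have codimension at most $2^g<N/2$. So they intersect non-trivially, and $\chi$ is unramified there. Hence $\chi$ is trivial. Propositions \ref{radon} and \ref{rank} give $K_i\cong K_{i'}$, which contradicts Proposition \ref{K}(2). \qed

\section{Distribution of values.}\label{values}

From now on, implied constants depend only on $g$, $n$, $r$ and the exponents $k_i$. We may assume that $q$ is large.

\subsection{Comparison of measures.}

The degree of $E$ modulo $2$ splits $\cB$ into two halves. They have equal measure, since $(-1)^{\deg\det}$ is a non-trivial automorphic character. Let $\mu_d$ be the normalized restriction of $\mu$ to the half with $\deg E\equiv d$. Let $\nu_d$ be the law of $E_\xi$, where $M\in\Pic^d(\Fq)$ and $\xi\in H^0(M)^*$ are chosen uniformly.

Call a point of $\cB$ \emph{bounded} if $2\deg E_1-\deg E\leq2g+n$ for all line subbundles $E_1\subset E$. Cusp forms vanish at the other points. Indeed, there $H^1(\mathcal Hom(E/E_1,E_1)(-S))=0$ for some $E_1$, so the value of the form equals its constant term.

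\begin{lm}\label{measure}
At bounded points, $\nu_d=(1+O(q^{-1}))\mu_d$. The remaining points have measure $O(q^{-1})$ for both $\nu_d$ and $\mu_d$.
\end{lm}

\begin{proof}
We count objects of groupoids with weight $1/|\Aut|$. Put $w=|\Pic^0(\Fq)|/(q-1)$. By the Siegel formula (\cite{HN}), bundles of degree $d+2g-2$ with lines over $S$ have total mass
$$w\,q^{3g-3}\zeta_X(2)\prod_{x\in S}(q^{\deg x}+1)=w\,q^{3g-3+n}(1+O(q^{-1})).$$
The extensions $E_\xi$ have total mass $w\,q^{d+1-g}$.

To present a bundle $E$ as an extension is to give a nowhere vanishing map $\omega\to E$ that lands in the chosen lines over $S$. Let $E$ be bounded. As $d$ is large, the maps that land in the lines form a vector space of dimension $d-n-4g+4$. Vanishing at a given geometric point is a condition of codimension two outside $S$, and of codimension one on $S$. So the maps with a zero lie in a hypersurface of bounded degree, and $E$ has $q^{d-n-4g+4}(1+O(q^{-1}))$ presentations. Since
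$$(d-n-4g+4)+(3g-3+n)=d+1-g,$$
the first claim follows.

If $E_\xi$ is not bounded, then some $M(-A)\to M$ with $2\deg A<d-4g+2-n$ lifts to $E_\xi$. So $\xi$ vanishes on $H^0(M(-A))$. For each $M$ there are $O(q^{d-4g+1-n})$ such $\xi$, out of $q^{d+1-g}$. This gives the second claim for $\nu_d$. It follows for $\mu_d$ by the first claim.
\end{proof}

\subsection{Proof of Theorem \ref{main}.}

\subsubsection{Uniformity.} We use the complexity of $\ell$-adic complexes defined in \cite{SFFK}. It bounds the sum of the Betti numbers. It is controlled under direct summands, and under the six operations along morphisms given by boundedly many equations of bounded degree. For $j_*\sigma$ it is bounded in terms of $g$ and $n$, because $\sigma$ is tame of rank two.

The triples $(X,S,M)$ vary in a family of finite type over $\mathbb Z$. Therefore all Betti numbers used below are $O(1)$. Likewise, $P^\vee\setminus U$ lies in a hypersurface of degree $O(1)$.

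\subsubsection{Normalization.} The sheaf $K$ is generically irreducible, self-dual and pure of weight zero, and $|\lambda|\leq2^d$. By \cite{De},
$$\sum_{D\in P(\Fq)}\lambda(D)^2=q^m(1+O(q^{-1/2})).$$
Parseval's identity applied to \eqref{whit} gives
$$\int f^2\,d\nu_d=c_f^2\,q^{1-g}(1+O(q^{-1/2})).$$
Fix two consecutive large values of $d$. Since $f$ is supported on bounded points, Lemma \ref{measure} shows that $c_f^2q^{1-g}=1+O(q^{-1/2})$. By \eqref{hyper} and the Lefschetz trace formula, for $\xi\in U(\Fq)$ we have
\begin{equation}\label{trace}
f(E_\xi)=\pm(1+O(q^{-1/2}))\,\tr(\Frob_\xi,L),
\end{equation}
where the factor in front depends only on $f$ and $d$.

\subsubsection{Equidistribution.} Let $\Omega$ be the set of all $E_\xi$ with $\xi\in U(\Fq)$, for all $M$ of the two chosen degrees. It does not depend on $f$. Lemma \ref{measure} gives $\mu(\Omega)=1-O(q^{-1})$, and \eqref{trace} gives $f=O(1)$ on $\Omega$.

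So, up to an error $O(q^{-1})$, the integral in Theorem \ref{main} is an average over $d$, $M$ and $\xi\in U(\Fq)$. By \cite{De}, for each $M$,
\begin{equation}\label{equi}
\frac1{|U(\Fq)|}\sum_{\xi\in U(\Fq)}\prod_i\tr(\Frob_\xi,L_i)^{k_i}=\tr\Bigl(\Frob,\bigl(\textstyle\bigotimes_iV_i^{\otimes k_i}\bigr)^{\mathrm{geom}}\Bigr)+O(q^{-1/2}),
\end{equation}
where the superscript denotes invariants of the geometric monodromy group.

For $k<N$, classical invariant theory shows that the invariants of $\Sp_N$ or $\SO_N$ in $V^{\otimes k}$ have dimension $\gamma_k$. They are spanned by products of the bilinear form, so the whole isometry group fixes them. The arithmetic monodromy preserves the forms. By Theorem \ref{mono}, the main term of \eqref{equi} is therefore $\prod_i\gamma_{k_i}$. It vanishes unless all $k_i$ are even, so the signs in \eqref{trace} play no role. \qed

\subsection{Proof of Corollary \ref{law}.}

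For (1), choose $q_0(g,n)$ so that $1-\mu(\Omega)$ and the errors in Theorem \ref{main} are at most $1/(g+n)$, for all $r\leq g+n$ and all $k_i<N$. Since $N\to\infty$, the mixed moments on $\Omega$ converge to Gaussian ones. The method of moments gives the claim.

In (2), Theorem \ref{mono} says that $G$ is the whole isometry group. So it is also the arithmetic monodromy group. Then for every $k$, the main term of \eqref{equi} is the $k$-th moment of the trace on a maximal compact subgroup of $G$. The law of this trace is symmetric and compactly supported, and the method of moments applies again. \qed

\begin{thebibliography}{CSUW}

\bibitem[ACGH]{ACGH} E.~Arbarello, M.~Cornalba, P.~Griffiths, J.~Harris, \emph{Geometry of algebraic curves, Vol.~I}, Springer, 1985.

\bibitem[Be]{Be} M.~Berry, \emph{Regular and irregular semiclassical wavefunctions}, J. Phys. A 10 (1977).

\bibitem[Bo]{Bo} E.~Bogdanova, \emph{Non-vanishing of quantum geometric Whittaker coefficients}, arXiv:2508.19058.

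\bibitem[BK]{BK} J.~Buttcane, R.~Khan, \emph{On the fourth moment of Hecke--Maass forms and the random wave conjecture}, Compos. Math. 153 (2017).

\bibitem[CSUW]{CSUW} A.~Cohen, A.~Steinbach, R.~Ushirobira, D.~Wales, \emph{Lie algebras generated by extremal elements}, J. Algebra 236 (2001).

\bibitem[De]{De} P.~Deligne, \emph{La conjecture de Weil, II}, Publ. Math. IH\'ES 52 (1980).

\bibitem[DPS]{DPS} R.~Donagi, T.~Pantev, C.~Simpson, \emph{Twistor Hecke eigensheaves in genus 2}, preprint, 2024.

\bibitem[Dr]{Dr} V.~Drinfeld, \emph{Two-dimensional $l$-adic representations of the fundamental group of a curve over a finite field and automorphic forms on $\GL(2)$}, Amer. J. Math. 105 (1983).

\bibitem[FR]{FR} J.~F{\ae}rgeman, S.~Raskin, \emph{Non-vanishing of geometric Whittaker coefficients for reductive groups}, arXiv:2207.02955.

\bibitem[FGV]{FGV} E.~Frenkel, D.~Gaitsgory, K.~Vilonen, \emph{On the geometric Langlands conjecture}, J. Amer. Math. Soc. 15 (2002).

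\bibitem[GS]{GS} R.~Guralnick, J.~Saxl, \emph{Generation of finite almost simple groups by conjugates}, J. Algebra 268 (2003).

\bibitem[HN]{HN} G.~Harder, M.~S.~Narasimhan, \emph{On the cohomology groups of moduli spaces of vector bundles on curves}, Math. Ann. 212 (1975).

\bibitem[HR]{HR} D.~Hejhal, B.~Rackner, \emph{On the topography of Maass waveforms for $\mathrm{PSL}(2,\mathbb Z)$}, Experiment. Math. 1 (1992).

\bibitem[HHL]{HHL} S.~Hua, B.~Huang, L.~Li, \emph{Joint value distribution of Hecke--Maass forms}, preprint, 2024.

\bibitem[HK]{HK} P.~Humphries, R.~Khan, \emph{On the random wave conjecture for dihedral Maa{\ss} forms}, Geom. Funct. Anal. 30 (2020).

\bibitem[Il]{Il} L.~Illusie, \emph{Th\'eorie de Brauer et caract\'eristique d'Euler--Poincar\'e (d'apr\`es P.~Deligne)}, Ast\'erisque 82--83 (1981).

\bibitem[Ka]{Ka} N.~Katz, \emph{Exponential sums and differential equations}, Ann. of Math. Studies 124, 1990.

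\bibitem[Laf]{Laf} L.~Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. 147 (2002).

\bibitem[La1]{La1} G.~Laumon, \emph{Correspondance de Langlands g\'eom\'etrique pour les corps de fonctions}, Duke Math. J. 54 (1987).

\bibitem[La2]{La2} G.~Laumon, \emph{Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil}, Publ. Math. IH\'ES 65 (1987).

\bibitem[Li]{Li} E.~Lindenstrauss, \emph{Invariant measures and arithmetic quantum unique ergodicity}, Ann. of Math. 163 (2006).

\bibitem[NT]{NT} D.~Nadler, J.~Taylor, \emph{The Whittaker functional is a shifted microstalk}, preprint, 2022.

\bibitem[Ri]{Ri} K.~Ribet, \emph{Galois action on division points of abelian varieties with real multiplications}, Amer. J. Math. 98 (1976).

\bibitem[Saw]{Saw} W.~Sawin, \emph{A geometric approach to the sup-norm problem for automorphic forms: the case of newforms on $\GL_2(\Fq(T))$ with squarefree level}, Proc. London Math. Soc. 123 (2021).

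\bibitem[SFFK]{SFFK} W.~Sawin, A.~Forey, J.~Fres\'an, E.~Kowalski, \emph{Quantitative sheaf theory}, J. Amer. Math. Soc. 36 (2023).

\bibitem[SGA7]{SGA7} P.~Deligne, N.~Katz, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique (SGA 7 II)}, Lecture Notes in Math. 340, 1973.

\bibitem[So]{So} K.~Soundararajan, \emph{Quantum unique ergodicity for $\SL_2(\mathbb Z)\backslash\mathbb H$}, Ann. of Math. 172 (2010).

\bibitem[Wa]{Wa} T.~Watson, \emph{Rankin triple products and quantum chaos}, Ph.D. thesis, Princeton University, 2002.

\end{thebibliography}

\end{document}
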